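# Beyond the Ultimate Ishii–Pastur Theorem: Anderson Localization for Typical Sampling Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Where the Lyapunov exponent $L$ is positive, the spectral measure of an ergodic Schrödinger operator is carried by a set of zero capacity. We show that typically this set can be taken countable. Over any ergodic system with Diophantine recurrence, a prevalent smooth sampling function gives Anderson localization on all of $\{L>0\}$, at every nonzero coupling. The same holds for block Jacobi operators. For translations of a torus of any dimension, a prevalent smooth function has the sharp transition at $L=\beta(\alpha)$, for all minimal frequencies and all nonzero couplings. Over any aperiodic system, a prevalent continuous function gives localization at all energies.

## 1. Introduction

A central question about ergodic Schrödinger operators is what a positive Lyapunov exponent implies about the spectral type. Let $T$ be an invertible Borel map of a compact metric space $\Omega$, and let $\mathbb P$ be an ergodic invariant probability measure. For a bounded real function $f$ and a real coupling $\lambda$, consider on $\ell^2(\mathbb Z)$

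$$
(H_\omega u)_n=u_{n+1}+u_{n-1}+\lambda f(T^n\omega)u_n, \tag{1.1}
$$

with Lyapunov exponent $L(E)$. The Ishii–Pastur theorem excludes absolutely continuous spectrum on $\{L>0\}$; see [DF]. Following Simon's half-line result [S], Wang, Zhang and Zhou [WZZ] proved its "ultimate" form: on $\{L>0\}$, the spectral measure is almost surely carried by a set of zero capacity.

The conclusion one hopes for is stronger. Call an operator *localized on* a Borel set $S$ if its spectral subspace for $S$ has an orthonormal basis of exponentially decaying eigenfunctions. Localization on $\{L>0\}$ can fail when orbits return exponentially close to their starting point [AS]. This leaves the following question.

**Problem 1.1.** For a typical sampling function, is fast recurrence the only obstruction to localization on $\{L>0\}$?

For generic smooth functions over shifts and skew-shifts, such a localization theorem was suggested by Chan, Goldstein and Schlag [CGS, §1, item (4)].

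We understand "typical" in the sense of prevalence [HSY]. A property holds for a *prevalent* $f$ in a function space if there is a random element $F$ of that space such that, for every fixed $f_0$, the function $f_0+F$ almost surely has the property. In particular, the property holds on a dense set.

**Theorem 1.1.** *Let $\Omega$ be a closed Riemannian manifold and $r\in\{0,1,\dots,\infty\}$. Suppose that for some $C,\tau,\kappa>0$,*

$$
\mathbb P\{\omega: d(T^n\omega,\omega)\le\rho\}\le Cn^\tau\rho^\kappa\qquad(n\ge1,\ \rho>0). \tag{1.2}
$$

*Then for a prevalent $f\in C^r(\Omega)$, every $\lambda\ne0$ and $\mathbb P$-a.e. $\omega$, the operator $H_\omega$ is localized on $\{L>0\}$.*

No mixing, smoothness of $T$, or largeness of $\lambda$ is assumed. Condition (1.2) holds for Diophantine translations and all ergodic skew products over them. It also holds for the skew-shift with any irrational frequency, for ergodic toral automorphisms, and for almost every irreducible interval exchange.

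For translations we determine the effect of fast recurrence exactly. Let $|\cdot|$ be the maximum norm on $\mathbb R^D$, let $\|x\|_{\mathbb T}$ be the distance from $x$ to $\mathbb Z^D$, and put

$$
\beta(\alpha)=\limsup_{n\to\infty}\frac1n\log\frac1{\|n\alpha\|_{\mathbb T}}.
$$

**Theorem 1.2.** *Let $D\ge1$ and $r\in\{1,2,\dots,\infty\}$. For a prevalent $f\in C^r(\mathbb T^D)$, the following hold for every minimal translation $T\omega=\omega+\alpha$ and every $\lambda\neq0$.*

*(a) For a.e. $\omega$, the operator $H_\omega$ is localized on $\{L>\beta(\alpha)\}$.*

*(b) For every $\omega$, the spectral measure on $\{0<L<\beta(\alpha)\}$ is purely singular continuous.*

Part (b) is the known sharp Gordon argument, and the new assertion is (a). Some functions have to be excluded: for $\cos4\pi x$ the threshold is $\beta(2\alpha)$, which can equal $2\beta(\alpha)$.

In the continuous category, neither the recurrence condition nor positivity of $L$ needs to be assumed.

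**Theorem 1.3.** *Suppose only that $\mathbb P$ has no atoms. For a prevalent $f\in C(\Omega)$ and every $\lambda\ne0$, we have $\inf_EL(E)>0$, and $H_\omega$ is localized on $\mathbb R$ for $\mathbb P$-a.e. $\omega$.*

Theorem 1.1 extends to the block Jacobi operators of [WZZ]. Let $A:\Omega\to\mathrm{GL}(m,\mathbb C)$ and $B:\Omega\to\mathrm{Her}(m)$ be bounded Borel maps with $\log^+\|A^{-1}\|\in L^1(\mathbb P)$. With $A_n=A(T^n\omega)$ and $B_n=B(T^n\omega)$, set

$$
(\mathcal H_\omega u)_n=A_{n-1}^*u_{n-1}+\bigl(B_n+\lambda f(T^n\omega)I_m\bigr)u_n+A_nu_{n+1}.
$$

Its nonnegative Lyapunov exponents are $L_1\ge\dots\ge L_m$. Call a Borel map $X:\Omega\to\mathbb T^D$ *Diophantine* if the points $x_n=X(T^n\omega)$ satisfy

$$
\mathbb P\{\|x_n-x_0\|_{\mathbb T}\le\rho\}\le Cn^\tau\rho^\kappa\qquad(n\ge1,\ \rho>0). \tag{1.3}
$$

Let $\mathbf P$ be the Gaussian measure on $C^\infty(\mathbb T^D)$ defined in Section 2.3.

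**Theorem 1.4.** *Let $X$ be Diophantine, let $f_0$ be a bounded real Borel function, and put $f=f_0+F\circ X$. For $\mathbf P$-a.e. $F$, every $\lambda\ne0$ and $\mathbb P$-a.e. $\omega$, the operator $\mathcal H_\omega$ is localized on $\{L_m>0\}$. Every eigenfunction with energy $E$ in this set satisfies*

$$
\limsup_{|n|\to\infty}\frac1{|n|}\log\|\psi_n\|\le-L_m(E).
$$

The proof also shows that the regions in these theorems contain the whole spectrum at large coupling, provided $\beta(\alpha)<\infty$ in Theorem 1.2(a).

**Corollary 1.5.** *For the typical $f$ of Theorem 1.2 or 1.4, the sum $L_1+\dots+L_m$ is continuous in $(E,\lambda)$ for $\lambda\neq0$. Moreover, $L_m(E)\ge\log|\lambda|-C$ for all real $E$, with $C$ independent of $E$ and $\lambda$.*

These results do not decide any individual sampling function or cover the analytic category. Nothing is claimed on the borderline $L=\beta(\alpha)$.

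### 1.1. Previous results and the nonperturbative difficulty

Proofs of localization throughout $\{L>0\}$ have relied on special structure. Examples are analyticity over a translation [J, BG], monotonicity or closeness to it (see [JLS] and its references), and independence or hyperbolicity of the base [KuS, ADZ]. This structure usually enters through a large deviation estimate. For general smooth functions even continuity of $L$ fails [WY, XZ]. The theorem of [CGS] treats Hölder functions, but it discards a null set of energies, and that set could carry the whole spectral measure.

Varying the sampling function to remove resonances is an idea of Chan [Cha] and Chulaevsky [Chu]. Chulaevsky's work is the closest to ours. He uses random expansions of $f$ to separate finite-volume spectra, and obtains localization at large coupling. We use the same source of randomness. The difficulty is that at a general coupling nothing quantitative is known at any initial scale.

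The transition at $L=\beta$ was proved for the almost Mathieu operator in [AYZ, JL], and its universality was conjectured in [JL]. It is known for analytic potentials of acceleration one [GJ, H] and for monotone and nearly monotone potentials [JLS]. These are one-frequency results. Theorem 1.2 allows any number of frequencies and critical points.

For continuous functions, Avila and Damanik [AD] showed that positivity of $L$ at all energies is a dense property over any aperiodic base. Damanik and Gorodetski [DG] showed that pure point spectrum is dense among limit-periodic potentials. In contrast with Theorem 1.3, a Baire generic continuous function over a minimal translation has almost surely no eigenvalues [BD].

### 1.2. Main ideas of the proof

The exceptional set of zero capacity in [WZZ] comes from the upper envelope theorem. Weak convergence of eigenvalue counting measures controls $\log|\det(\mathcal H_I-E)|$ only for quasi-every $E$, because eigenvalues may cluster near $E$. We prove that for typical $f$ the function $\log|E-\cdot|$ is uniformly integrable with respect to these measures, down to a subexponential distance from $E$. The determinant then grows at the Thouless rate on every nonresonant interval, at *every* energy. This replaces the large deviation estimate, and requires no rate in the ergodic theorem.

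Uniform integrability follows from separation of the spectra of disjoint intervals. We test separation on many phases at once, using perturbations with disjoint supports. The failure probability is then small enough to cover all couplings, and all frequencies of a translation, simultaneously.

For a Liouville translation with near-period $q$, a bump separating $\omega$ from $\omega+q\alpha$ is too expensive in the smooth category. We vary the *slope* of $f$ instead. This loses exactly one factor $\|q\alpha\|_{\mathbb T}$, which gives the sharp threshold.

### 1.3. Organization of the paper

Section 2 collects standard facts and defines $\mathbf P$. Section 3 proves the separation estimates. Section 4 converts them into determinant asymptotics and decay of solutions. The main results are proved in Section 5.

## 2. Preliminaries

### 2.1. Cocycle

Intervals of sites are finite intervals of $\mathbb Z$. For $I=[a,b]$, let $\mathcal H_I$ be the Dirichlet restriction and $G_I=(\mathcal H_I-E)^{-1}$. Let $\mathcal T_I$ be the transfer matrix taking $(\psi_a,\psi_{a-1})$ to $(\psi_{b+1},\psi_b)$, and write $\mathcal T_n=\mathcal T_{[0,n-1]}$. Then

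$$
L^k:=L_1+\dots+L_k=\inf_n\frac1n\int\log\|\wedge^k\mathcal T_n\|\,d\mathbb P,\qquad L^0:=0.
$$

If $\Phi_I$ is the upper-left $m\times m$ block of $\mathcal T_I$, then for real $E\notin\sigma(\mathcal H_I)$,

$$
|\det(\mathcal H_I-E)|=|\det\Phi_I|\prod_{j\in I}|\det A_j|,\qquad G_I(a,b)=G_I(b,a)^*=-(A_b\Phi_I)^{-1}. \tag{2.1}
$$

For $a<y\le b$, the resolvent identity gives

$$
G_I(y,a)=-G_I(y,y)A_{y-1}^*G_{[a,y-1]}(y-1,a), \tag{2.2}
$$

and there is a mirror formula for $G_I(y,b)$. Every solution of $\mathcal H_\omega\psi=E\psi$ satisfies

$$
\psi_y=-G_I(y,a)A_{a-1}^*\psi_{a-1}-G_I(y,b)A_b\psi_{b+1}\qquad(y\in I). \tag{2.3}
$$

A *generalized eigenfunction* is a nonzero solution with $\|\psi_n\|\le C(1+|n|)$. By Schnol's theorem, one exists at spectrally almost every energy. Localization on $S$ therefore follows if all generalized eigenfunctions with energy in $S$ decay exponentially.

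### 2.2. Density of states

Let $\mathcal N$ be the density of states, normalized as a probability measure. The Thouless formula ([KS]; see [WZZ, Theorem 2.1] for this setting) reads

$$
L^m(E)=m\int\log|E-x|\,d\mathcal N(x)-\int\log|\det A|\,d\mathbb P. \tag{2.4}
$$

Cutting one bond is a perturbation of rank $2m$. Hence, if $\mathcal N_n$ is the expected normalized eigenvalue counting measure of $\mathcal H_{[0,n-1]}$,

$$
\sup_E\bigl|\mathcal N_n((-\infty,E])-\mathcal N((-\infty,E])\bigr|\le 2/n. \tag{2.5}
$$

**Lemma 2.1.** *For a.e. $\omega$, the following hold as $n\to\infty$, uniformly over intervals $I\subset[-n,n]$.*

*(a) For every continuous $\chi$, $\ \operatorname{tr}\chi(\mathcal H_I)=m|I|\int\chi\,d\mathcal N+o(n)$.*

*(b) For every real $E$ and $k\le m$, $\ \log\|\wedge^k\mathcal T_I\|\le|I|L^k(E)+o(n)$.*

*(c) $\sum_{j\in I}\log|\det A_j|=|I|\int\log|\det A|\,d\mathbb P+o(n)$ and $\max_{j\in I}\log^+\|A_j^{-1}\|=o(n)$.*

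*Proof.* By Birkhoff's theorem, the sum of an integrable function over $I$ equals $|I|$ times its mean plus $o(n)$, uniformly in $I$. This gives (c). It gives (a) for polynomials, and hence for continuous $\chi$.

Part (b) is the Craig–Simon bound [CS]. For $p\ge1$ and a bounded open interval $Q$ with rational endpoints, let $\chi_{p,Q}=\sup_{E\in Q}\log\|\wedge^k\mathcal T_p\|$. Subadditivity, averaged over the $p$ ways of tiling $I$, gives

$$
\log\|\wedge^k\mathcal T_I\|\le\frac1p\sum_{j\in I}\chi_{p,Q}(T^j\omega)+o(n)\qquad(E\in Q).
$$

Finally, $\inf_{p,\,Q\ni E}p^{-1}\int\chi_{p,Q}\,d\mathbb P=L^k(E)$. ∎

### 2.3. Gaussian sampling functions

Put $w_k=\exp(\log^2(2+|k|))$, and let $\xi_k$ be independent standard Gaussian variables. Let $\mathbf P$ be the law of

$$
F(x)=\sum_{k\in\mathbb Z^D}\frac{\xi_k}{w_k}\bigl(\cos2\pi k\cdot x+\sin2\pi k\cdot x\bigr).
$$

This function is almost surely $C^\infty$. Its Cameron–Martin norm is $\|g\|_*^2=\sum_kw_k^2|\hat g(k)|^2$.

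Fix an even $\varphi\ge0$ supported in $[-1,1]^D$, with integral one and $|\hat\varphi(\xi)|\le Ce^{-c\sqrt{|\xi|}}$. Any even normalized bump of Gevrey class $2$ will do. Write $\varphi_\rho=\rho^{-D}\varphi(\cdot/\rho)$.

**Lemma 2.2.** *(a) If $|\chi|\le1$ and $\rho\le1/4$, then $\|\chi*\varphi_\rho\|_*\le\exp(C\log^2(1/\rho))$.*

*(b) Let $g_1,\dots,g_K$ be linearly independent real functions with $\|g_i\|_*<\infty$. Then $F=F'+\sum_is_ig_i$, where $(s_1,\dots,s_K)$ is independent of $F'$ and has density at most $\prod_i\|g_i\|_*$.*

*Proof.* (a) The $k$-th Fourier coefficient is at most $Ce^{-c\sqrt{\rho|k|}}$ in modulus. The terms with $|k|\le\rho^{-2}$ obey the stated bound. The remaining terms have bounded sum, since there $\sqrt{\rho|k|}\ge|k|^{1/4}$.

(b) Project orthogonally, with respect to $\|\cdot\|_*$, onto the span of the $g_i$. The vector $s$ is Gaussian with covariance $\Gamma^{-1}$, where $\Gamma$ is the Gram matrix. Its density is at most $\sqrt{\det\Gamma}$, and Hadamard's inequality applies. ∎

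## 3. Separation of finite-volume spectra

We treat two settings together. In both, $f=f_0+F\circ X$.

- **(D)** is the setting of Theorem 1.4.
- **(T)** is the scalar operator (1.1) over a minimal translation of $\Omega=\mathbb T^D$, with $X=\mathrm{id}$ and $f_0$ Lipschitz.

In both settings there is $\kappa'>0$ such that

$$
\mathbb P\{\|x_0-x\|_{\mathbb T}\le\rho\}\le C\rho^{\kappa'}\qquad\text{for all }x\in\mathbb T^D,\ \rho>0. \tag{3.1}
$$

This is clear in (T). In (D), let $U$ be the event in (3.1), suppose $p=\mathbb P(U)>0$, and take $n=\lceil2/p\rceil$. By Cauchy–Schwarz, $\sum_{0\le i,j<n}\mathbb P(T^{-i}U\cap T^{-j}U)\ge n^2p^2$, and the diagonal contributes at most $n^2p^2/2$. So for some $0<k<n$,

$$
p^2/2\le\mathbb P(U\cap T^{-k}U)\le C(3/p)^\tau(2\rho)^\kappa,
$$

which proves (3.1).

### 3.1. Testing many phases

Let $Y_\omega\subset\mathbb T^D$ be the closed $\rho$-neighbourhood of $M$ points that depend measurably on $\omega$, each having the law of $x_0$. By (3.1), for each $\omega$,

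$$
\mathbb P\{\omega':Y_{\omega'}\cap Y_\omega\ne\emptyset\}\le CM^2\rho^{\kappa'}. \tag{3.2}
$$

**Lemma 3.1.** *Suppose that the right side of (3.2) is at most $\eta$. Let $\mathcal B\subset\Omega\times C(\mathbb T^D)$ be a Borel set such that, for each $\omega$:*

*(i) whether $(\omega,F)\in\mathcal B$ depends only on $F|_{Y_\omega}$;*

*(ii) there is $g_\omega\neq0$, vanishing outside $Y_\omega$ and with $\|g_\omega\|_*<\infty$, such that for every $F$,*

$$
\|g_\omega\|_*\operatorname{Leb}\{s:(\omega,F+sg_\omega)\in\mathcal B\}\le\eta .
$$

*Write $\mathcal B_F=\{\omega:(\omega,F)\in\mathcal B\}$. Then for every integer $K\ge1$,*

$$
\mathbf P\{F:\mathbb P(\mathcal B_F)\ge2K\eta\}\le K^{-K}.
$$

*Proof.* Call $(\omega_1,\dots,\omega_K)$ *disjoint* if the sets $Y_{\omega_i}$ are pairwise disjoint. For such a tuple, apply Lemma 2.2(b) to the functions $g_{\omega_i}$. Given $F'$, the event $\omega_i\in\mathcal B_F$ depends only on $s_i$. Hence all $K$ events occur with $\mathbf P$-probability at most $\eta^K$.

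By Fubini's theorem, the $\mathbb P^K$-measure of the disjoint tuples in $\mathcal B_F^K$ has expectation at most $\eta^K$. If $\mathbb P(\mathcal B_F)\ge2K\eta$, choosing the $\omega_i$ successively shows that this measure is at least $(K\eta)^K$. Markov's inequality finishes the proof. ∎

We also use a finite-volume form of rank-one averaging (compare [SW]). Let $M_s$ be obtained from a real symmetric matrix by adding $s$ to its $(z,z)$ entry. Then

$$
\operatorname{diam}\{s:\ \exists\text{ real }u\text{ with }u_z=1,\ \|u\|\le R,\ \|M_su\|\le\delta\}\le2R\delta. \tag{3.3}
$$

Indeed, two such pairs $(s,u)$ and $(s',u')$ satisfy $s-s'=\langle M_su,u'\rangle-\langle u,M_{s'}u'\rangle$.

### 3.2. Separated orbit segments

Put $t=1/\lambda$ and $h_I=t\mathcal H_I$. Thus $h_I$ is multiplication by $f(T^j\omega)$ plus $t$ times a uniformly bounded matrix that does not depend on $F$. This description also defines $h_I$ at $t=0$. Let

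$$
\varepsilon_N=\exp(-\log^3N).
$$

Let $\mathcal R_N(I,J)$ be the set of $\omega$ such that

$$
\|x_i-x_j\|_{\mathbb T}\ge1/N\quad(i\in I,\ j\in J),\qquad\operatorname{dist}(\sigma(h_I),\sigma(h_J))\le\varepsilon_N .
$$

In (T), for $z\in I\setminus J$, let $\mathcal R_N(I,J,z)$ be the set of $\omega$ with the following two properties:

- $\|x_z-x_j\|_{\mathbb T}\ge1/N$ for all $j\in(I\cup J)\setminus\{z\}$;
- there are $E'\in\sigma(h_J)$ and $u\in\mathbb R^I$ with $u_z=1$, $\|u\|\le N$ and $\|(h_I-E')u\|\le\varepsilon_N$.

**Proposition 3.2.** *For $\mathbf P$-a.e. $F$ there is $N_0$ such that each of these events has probability at most $N^{-8}$ whenever $N\ge N_0$, $|\lambda|\ge1/N$ and $I,J\subset[-N,N]$.*

*In (T), the null set and $N_0$ do not depend on $\alpha$, and the bound also holds for $\mathcal R_N(I,J+k)$ with any $k\in\mathbb Z$.*

*Proof.* The events are determined by $I,J,z$, by $t\in[-N,N]$, and in (T) by $\alpha$ and $\alpha'=k\alpha$. We treat $\alpha$ and $\alpha'$ as free points of $\mathbb T^D$, so that the points attached to $J+k$ are $\omega+\alpha'+j\alpha$ with $j\in J$. For the second event, $\alpha'=0$. Ergodicity plays no role in this proof.

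Fix these data, and enlarge the events by replacing $1/N$ with $1/(2N)$ and $\varepsilon_N$ with $2\varepsilon_N$. Let $Y_\omega$ be the $\rho$-neighbourhood of the points attached to the two intervals. Here $\rho=N^{-b}$, with $b\ge2$ fixed so that the right side of (3.2) is at most $\eta=N^{-10}$ for large $N$.

Put $Z=\{x_i:i\in I\}$ for the first event and $Z=\{x_z\}$ for the second. Let $g_\omega=\chi*\varphi_{\rho/2}$, where $\chi$ is the indicator of the $\rho/2$-neighbourhood of $Z$. Then $g_\omega=1$ on $Z$, and $g_\omega$ vanishes at distance greater than $\rho$ from $Z$. By Lemma 2.2(a), $\|g_\omega\|_*\le\exp(C\log^2N)$.

If the separation requirement fails at $\omega$, the set in (ii) is empty. Otherwise, adding $sg_\omega$ to $F$ leaves the matrix of the second interval unchanged.

- For the first event it replaces $h_I$ by $h_I+s$. The set in (ii) has measure at most $4(3mN)^2\varepsilon_N$.
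- For the second it adds $s$ to the $(z,z)$ entry of $h_I$. By (3.3), the set in (ii) has measure at most $12N^2\varepsilon_N$.

Thus Lemma 3.1 applies for large $N$. With $K=N$, the enlarged event has probability less than $2N^{-9}$, except for a set of $F$ of measure at most $N^{-N}$.

Now take the continuous parameters in a net of mesh $\varepsilon_N^2$. There are at most $\exp(C\log^3N)$ choices of data. By the Borel–Cantelli lemma, for a.e. $F$ the bound holds for all of them once $N$ is large. Moving arbitrary parameters to the net changes the points and the matrices by at most $C_fN\varepsilon_N^2$. For large $N$, the original event is therefore contained in the enlarged event at a point of the net. ∎

### 3.3. Nearly periodic orbit segments

This subsection concerns (T). Put

$$
\theta(q)=\exp(-\log^4q).
$$

Call $q$ a *near-period* of $\alpha$ if $q\alpha=p+v$, where $p\in\mathbb Z^D$, the point $p/q$ has order exactly $q$ in $\mathbb T^D$, and $e^{-q^2}\le|v|\le\theta(q)$. For large $q$ this implies

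$$
\|k\alpha\|_{\mathbb T}\ge\frac1q-|v|\ge\frac1{2q}\qquad(0<|k|<q). \tag{3.4}
$$

For $z\in\{0,1\}$, write $z_l=z+lq$ and $J_l=(z_{l-1},z_{l+1})\cap\mathbb Z$. Let $\mathcal S_q$ be the set of $\omega$ for which there exist $z\in\{0,1\}$, $0<|l|\le\theta(q)/|v|$, $E'\in\sigma(h_{J_0})$ and $u\in\mathbb R^{J_l}$ with

$$
u_{z_l}=1,\qquad\|u\|\le e^{\sqrt q},\qquad\|(h_{J_l}-E')u\|\le|v|e^{-2\sqrt q}. \tag{3.5}
$$

**Proposition 3.3.** *For $\mathbf P$-a.e. $F$ there is $q_0$ such that $\mathbb P(\mathcal S_q)\le q^{-2}$ for all $q\ge q_0$, all $|\lambda|\ge1/q$, and all $\alpha$ with near-period $q$.*

*Proof.* Fix $z,t,p,v$. Enlarge the event by doubling both the range of $l$ and the last bound in (3.5). Let $\rho=q^{-13}$ and $\eta=q^{-10}$, and let $Y_\omega$ be the $\rho$-neighbourhood of $\{x_j:j\in J_0\}$. Since $x_{j+lq}=x_j+lv$ and $|lv|\le2\theta(q)\le\rho/4$, condition (i) holds.

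Choose a coordinate $i$ with $|v_i|=|v|$. Let $\chi(x)=(x-x_z)_i$ on the ball of radius $\rho/2$ about $x_z$, let $\chi=0$ elsewhere, and put $g_\omega=\chi*\varphi_{\rho/4}$. Because $\varphi$ is even, $g_\omega=\chi$ on the ball of radius $\rho/4$. Together with (3.4), this gives

$$
g_\omega(x_{z_l})=lv_i,\qquad g_\omega(x_j)=0\quad(j\in J_l\setminus\{z_l\}).
$$

Hence adding $sg_\omega$ to $F$ leaves $h_{J_0}$ unchanged and adds $slv_i$ to the $(z_l,z_l)$ entry of $h_{J_l}$.

By (3.3), each pair $(E',l)$ accounts for a set of $s$ of measure at most $4e^{-\sqrt q}/|l|$. There are fewer than $2q$ values of $E'$, and $|l|\le e^{q^2}$. The total measure is thus at most $Cq^3e^{-\sqrt q}$. Since $\|g_\omega\|_*\le\exp(C\log^2q)$, condition (ii) holds for large $q$. Lemma 3.1 with $K=q^3$ bounds the probability of the enlarged event by $2q^{-7}$, outside a set of $F$ of measure at most $e^{-q^3}$.

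Take all $z$, all $p$ modulo $q$, and a net of mesh $e^{-3q^2}$ in the allowed $(t,v)$. This gives at most $e^{Cq^2}$ choices. Moving to the net changes the matrices in (3.5) by at most $C_fe^{-2q^2}=o(|v|e^{-3\sqrt q})$, and changes $|v|$ by a factor $1+o(1)$. We conclude as in Proposition 3.2. ∎

## 4. Growth of determinants and decay of solutions

Fix $F$ for which Proposition 3.2 holds, and fix $\lambda\ne0$.

### 4.1. Counting eigenvalues

Put

$$
N_\ell=\lceil\exp(\log^5\ell)\rceil,\qquad\delta_\ell=\exp(-\log^{16}\ell).
$$

An integer $d_\ell\ge\ell$ is a *spacing* if, with probability at least $1-\ell^{-3}$, we have $\|x_j-x_{j'}\|_{\mathbb T}\ge1/N_\ell$ whenever $j$ and $j'$ lie in two different intervals among

$$
I_i=[id_\ell,\ id_\ell+\ell),\qquad0\le i<\ell.
$$

Let $\ell_0$ be a large constant, independent of $\alpha$ and $\lambda$. Call $n$ *admissible* if $\ell d_\ell\le n$ for all $\ell_0\le\ell\le n^{1/3}$.

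**Lemma 4.1.** *Spacings exist for all $\ell\ge\ell_0$. In (D) they can be chosen so that every $n$ is admissible. In (T) they can be chosen so that a large $n$ is admissible whenever*

$$
\|k\alpha\|_{\mathbb T}\ge\frac{\theta(k)}{10n}\qquad(1\le k\le n^{2/3}). \tag{4.1}
$$

*Proof.* In (D), condition (1.3) shows that $d_\ell=\ell$ works.

In (T), let $q$ minimize $\|q\alpha\|_{\mathbb T}$ over $1\le q\le\ell^2$. Write $q\alpha=p+v$ with $p\in\mathbb Z^D$ and $|v|=\|q\alpha\|_{\mathbb T}>0$. If $|v|\ge1/N_\ell$, take $d_\ell=\ell$. Otherwise take $d_\ell=\ell+\lceil q/(N_\ell|v|)\rceil$. In the latter case, sites of different intervals are at a distance $k$ with $d_\ell-\ell<k<\ell d_\ell$, so

$$
\frac1{N_\ell}\le\frac{k|v|}q\le\frac{3\ell^2}{N_\ell}\le\frac1{2q}.
$$

The distance from $k\alpha$ to $q^{-1}\mathbb Z^D$ is then $k|v|/q$, and hence $\|k\alpha\|_{\mathbb T}\ge1/N_\ell$.

In both cases $\ell d_\ell\le2\ell^2+\ell^3/(N_\ell|v|)$. If (4.1) holds and $\ell_0\le\ell\le n^{1/3}$, this is at most

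$$
2n^{2/3}+10n\ell^3\exp(16\log^4\ell-\log^5\ell)\le n. \qquad∎
$$

Choose $\ell_1\ge\ell_0$ such that $N_\ell\ge\max(N_0,1/|\lambda|,\ell^2)$ and $\varepsilon_{N_\ell}\ge2\delta_\ell$ for all $\ell\ge\ell_1$.

**Lemma 4.2.** *For $\ell\ge\ell_1$ and $E\in\mathbb R$, let $\Delta=(E-|\lambda|\delta_\ell,\,E+|\lambda|\delta_\ell)$.*

*(a) $\mathcal N(\Delta)\le6/\ell$.*

*(b) For a.e. $\omega$ there is $C_\omega$, independent of $E$ and $\ell$, with the following property. If $n\ge\ell d_\ell$ and $I\subset[-n,n]$, then $\mathcal H_I$ has at most $C_\omega n/\ell$ eigenvalues in $\Delta$.*

*Proof.* Let $\mathcal E_\ell$ be the event that two of the matrices $h_{I_i}$ have spectra within $2\delta_\ell$ of each other. It does not depend on $E$. By Proposition 3.2 and stationarity,

$$
\mathbb P(\mathcal E_\ell)\le\ell^{-3}+\ell^2N_\ell^{-8}\le2\ell^{-3}.
$$

Call a site $j$ *marked* if $\mathcal H_{[j,j+\ell)}$ has an eigenvalue in $\Delta$. Then

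$$
\#\{0\le i<\ell:\ j+id_\ell\text{ is marked}\}\le1+\ell\,\mathbf 1_{\mathcal E_\ell}(T^j\omega). \tag{4.2}
$$

Taking expectations shows that a site is marked with probability at most $\ell^{-1}+2\ell^{-3}$. This bounds $\mathcal N_\ell(\Delta)$, and (2.5) gives (a).

The function $\Xi=\sum_{\ell\ge\ell_1}\ell\,\mathbf 1_{\mathcal E_\ell}$ is integrable. Sum (4.2) over $-2n\le j\le n$ and apply Birkhoff's theorem to $\Xi$. Each marked site of $[-n,n]$ is counted $\ell$ times, so there are at most $C_\omega n/\ell$ of them. Some residue class modulo $\ell$ therefore contains at most $C_\omega n/\ell^2$ marked sites of $[-n,n]$.

Cut $I$ into blocks of length $\ell$ that start in this class, together with two end pieces. The blocks contribute at most $m\ell\cdot C_\omega n/\ell^2$ eigenvalues to $\Delta$. The end pieces contribute at most $2m\ell\le2mn/\ell$. Restoring the bonds is a perturbation of rank $O(n/\ell)$, which proves (b). ∎

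### 4.2. Determinant asymptotics

Given $E$, call $I\subset[-n,n]$ *$n$-resonant* if $\operatorname{dist}(E,\sigma(\mathcal H_I))<\exp(-n^{1/4})$.

**Proposition 4.3.** *For a.e. $\omega$ and every $E\in\mathbb R$, as $n\to\infty$ through admissible values,*

$$
\log|\det(\mathcal H_I-E)|\ge m|I|\int\log|E-x|\,d\mathcal N(x)-o(n), \tag{4.3}
$$

$$
\|G_I(a,b)\|\le e^{-L_m(E)|I|+o(n)}, \tag{4.4}
$$

*uniformly over the intervals $I=[a,b]\subset[-n,n]$ that are not $n$-resonant.*

*Proof.* Fix a large $s_0$, and let $\nu(s)$ be the number of eigenvalues of $\mathcal H_I$ at distance less than $e^{-s}$ from $E$. Since $I$ is not resonant,

$$
\log|\det(\mathcal H_I-E)|=\operatorname{tr}\log\max(|\mathcal H_I-E|,e^{-s_0})-\int_{s_0}^{n^{1/4}}\nu(s)\,ds .
$$

By Lemma 2.1(a), the trace is at least $m|I|\int\log|E-x|\,d\mathcal N(x)-o(n)$.

For $s$ in the range of integration, take $\ell=\lfloor s^{4/3}\rfloor$. Then $\ell_1\le\ell\le n^{1/3}$ and $e^{-s}\le|\lambda|\delta_\ell$. Lemma 4.2(b) gives $\nu(s)\le2C_\omega ns^{-4/3}$, so the integral is at most $6C_\omega ns_0^{-1/3}$. Since $s_0$ is arbitrarily large, (4.3) follows.

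By (2.1), (2.4) and Lemma 2.1(c), we obtain $|\det\Phi_I|\ge e^{L^m|I|-o(n)}$. As in [WZZ], we compare with an exterior power, using Lemma 2.1(b):

$$
\|\Phi_I^{-1}\|=\frac{\|\wedge^{m-1}\Phi_I\|}{|\det\Phi_I|}\le e^{(L^{m-1}-L^m)|I|+o(n)}.
$$

Now (2.1) and Lemma 2.1(c) give (4.4). ∎

### 4.3. Decay of generalized eigenfunctions

Call $n$ *regular* for $\omega$ if it is admissible and the points $x_{-n},\dots,x_n$ are pairwise at distance at least $1/N_n$. The next proof uses the familiar two-box alternative of [vDK].

**Proposition 4.4.** *For a.e. $\omega$ the following holds. Let $\psi$ be a generalized eigenfunction whose energy satisfies $\gamma=L_m(E)>0$. Then, as $n\to\infty$ through regular values,*

$$
\|\psi_y\|\le e^{-\gamma|y|+o(n)}\qquad\text{uniformly for }|y|\le n/2.
$$

*Proof.* By Proposition 3.2 and the Borel–Cantelli lemma, for a.e. $\omega$ and all large $n$, no event $\mathcal R_{N_n}(I,J)$ with $I,J\subset[-n,n]$ occurs. Also $|\lambda|\varepsilon_{N_n}\ge2\exp(-n^{1/4})$ for large $n$. So, for large regular $n$ and any $E$, two disjoint subintervals of $[-n,n]$ cannot both be $n$-resonant.

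If $[a,b]\subset[-n,n]$ contains no $n$-resonant subinterval, then (2.2), (2.3), (4.4) and the linear bound on $\psi$ give

$$
\|\psi_y\|\le e^{o(n)}\bigl(e^{-\gamma(y-a)}+e^{-\gamma(b-y)}\bigr)\qquad(a\le y\le b). \tag{4.5}
$$

Fix $0<\epsilon<1/4$ and put $k=\lfloor\epsilon n\rfloor$. For large $n$, the interval $[-k,k]$ contains a resonant subinterval, since otherwise (4.5) would fail at a fixed site where $\psi\ne0$. Hence $(k,n]$ and $[-n,-k)$ contain none. Applying (4.5) to these two intervals gives

$$
\|\psi_y\|\le e^{-\gamma|y|+\gamma\epsilon n+o(n)}\qquad(k<|y|\le n/2).
$$

The same bound is trivial for $|y|\le k$. Let $\epsilon\to0$. ∎

## 5. Proof of main results

### 5.1. Diophantine systems

*Proof of Theorem 1.4.* By (1.3) and the Borel–Cantelli lemma, for a.e. $\omega$ all large $n$ are regular. Proposition 4.4 with $n=2|y|$ gives the stated decay for every generalized eigenfunction with $L_m(E)>0$. Schnol's theorem then gives localization. ∎

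*Proof of Theorem 1.1.* Let $X$ be a smooth embedding of $\Omega$ into some $\mathbb T^D$. It is bi-Lipschitz, so (1.2) implies (1.3). Apply Theorem 1.4 with $m=1$, $A=1$ and $B=0$. The random function $F\circ X$ lies in $C^r(\Omega)$. ∎

*Proof of Corollary 1.5.* Let $\widetilde{\mathcal N}_t$ be the density of states of $t\mathcal H_\omega$, where $t=1/\lambda$. It is weakly continuous in $t$. Lemma 4.2(a) with $\ell=\lfloor s^4\rfloor$ gives, for every $R$,

$$
\widetilde{\mathcal N}_t\bigl((E'-e^{-s},E'+e^{-s})\bigr)\le C_Rs^{-4}\qquad(E'\in\mathbb R,\ s\ge1,\ 0<|t|\le R). \tag{5.1}
$$

So the logarithmic singularity is uniformly integrable. Consequently $\int\log|E'-x|\,d\widetilde{\mathcal N}_t(x)$ is continuous in $(E',t)$, and it is at least $\log(1+|E'|)-C$ for $0<|t|\le1$.

By (2.4), $L^m$ is continuous, and $L^m(E)\ge m\log(|\lambda|+|E|)-C$ for $|\lambda|\ge1$. The one-step transfer matrix gives $L_1(E)\le\log(|\lambda|+|E|)+C$. Since $L_m\ge L^m-(m-1)L_1$, the lower bound follows. For $|\lambda|<1$ it is trivial. ∎

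### 5.2. Translations

*Proof of Theorem 1.2(a).* The division into resonant and nonresonant sites follows the scheme of [JL].

Fix $F$ satisfying Propositions 3.2 and 3.3. Then fix $\lambda\ne0$ and a minimal $\alpha$ with $\beta=\beta(\alpha)<\infty$. For a.e. $\omega$, Propositions 4.3 and 4.4 hold. By the Borel–Cantelli lemma, we may also assume for all large $q$ that:

- no event $\mathcal R_{q^3}(I,J,z)$ with $I,J\subset[-2q,2q]$ occurs;
- if $q$ is a near-period, then $\mathcal S_q$ does not occur.

Let $\psi$ be a real generalized eigenfunction with $L=L(E)>\beta$. Normalize it so that $\psi_z=1$ for some $z\in\{0,1\}$. We prove that

$$
|\psi_y|\le e^{-(L-\beta)|y|+o(|y|)}. \tag{5.2}
$$

Put $n=2|y|$. If $\|k\alpha\|_{\mathbb T}\ge\theta(k)/n$ for all $1\le k\le2n$, then $n$ is regular by Lemma 4.1, and Proposition 4.4 gives (5.2).

Otherwise, let $q\le4|y|$ be the least positive integer with $\|q\alpha\|_{\mathbb T}<\theta(q)/n$. Write $q\alpha=p+v$ with $|v|=\|q\alpha\|_{\mathbb T}$. Then $q\to\infty$ as $|y|\to\infty$, and $|v|\ge e^{-\beta q-o(q)}$. If $p/q$ had order $q'<q$, we would have $\|q'\alpha\|_{\mathbb T}\le|v|<\theta(q')/n$, against the choice of $q$. Thus $q$ is a near-period, and

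$$
n|v|\le\theta(q). \tag{5.3}
$$

By (3.4) and Lemma 4.1, $\lfloor q/3\rfloor$ is regular and $2q$ is admissible.

*Step 1: the intervals between the sites $z_l$.* Let $u$ be the restriction of $\psi$ to $I=[-\lfloor q/8\rfloor,\lfloor q/8\rfloor]$. Then $u_z=1$ and $\|u\|\le q^3$. Proposition 4.4 at scale $\lfloor q/3\rfloor$ gives $\|(H_I-E)u\|\le e^{-Lq/9}$.

Let $J\subset J_0\setminus\{z\}$ be an interval. The separation requirement of $\mathcal R_{q^3}(I,J,z)$ holds by (3.4), and this event does not occur. Hence $\|(H_I-E')u\|>|\lambda|\exp(-27\log^3q)$ for every $E'\in\sigma(H_J)$. It follows that

$$
\operatorname{dist}(E,\sigma(H_J))\ge2\exp(-28\log^3q).
$$

In particular $J$ is not $2q$-resonant, and (4.3) gives $|\det(H_J-E)|\ge e^{L|J|-o(q)}$.

For $|l|\le n$, (5.3) shows that the eigenvalues of $H_{J+lq}$ differ from those of $H_J$ by at most $C\theta(q)$. Since $q\theta(q)\exp(28\log^3q)\to0$, we obtain

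$$
\|G_{J+lq}\|\le\exp(28\log^3q),\qquad|\det(H_{J+lq}-E)|\ge e^{L|J|-o(q)}. \tag{5.4}
$$

Write $\Lambda_l=(z_l,z_{l+1})\cap\mathbb Z$. By (2.1), (2.2) and (5.4), for $-n-1\le l\le n$ and $j\in\Lambda_l$,

$$
|G_{\Lambda_l}(j,z_l+1)|\le e^{-L(j-z_l)+o(q)},\qquad|G_{\Lambda_l}(j,z_{l+1}-1)|\le e^{-L(z_{l+1}-j)+o(q)}. \tag{5.5}
$$

The error terms are uniform in $l$.

*Step 2: the sites $z_l$.* For $|l|\le n$, define $u^{(l)}\in\mathbb R^{J_l}$ by

$$
u^{(l)}_{z_l}=1,\qquad u^{(l)}=-G_{\Lambda_l}(\cdot,z_l+1)\ \text{ on }\Lambda_l,\qquad u^{(l)}=-G_{\Lambda_{l-1}}(\cdot,z_l-1)\ \text{ on }\Lambda_{l-1}.
$$

By (5.4), $1\le\|u^{(l)}\|\le e^{\sqrt q}$. The vector $(H_{J_l}-E)u^{(l)}$ is supported at $z_l$, and we denote its value there by $a_l$. Pairing this vector with $\psi|_{J_l}$, and using symmetry and (5.5), gives

$$
|a_l|\,|\psi_{z_l}|\le e^{-Lq+o(q)}\max\bigl(|\psi_{z_{l-1}}|,|\psi_{z_{l+1}}|\bigr). \tag{5.6}
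$$

For $l=0$ this yields $|a_0|\le e^{-Lq+o(q)}$. So some $E'\in\sigma(H_{J_0})$ satisfies $|E-E'|\le e^{-Lq+o(q)}$. Since $\mathcal S_q$ does not occur, (5.3) implies that for $0<|l|\le n$,

$$
|a_l|+e^{\sqrt q}|E-E'|\ge\|(H_{J_l}-E')u^{(l)}\|>|\lambda||v|e^{-2\sqrt q}\ge e^{-\beta q-o(q)}.
$$

Because $L>\beta$, we conclude that $|a_l|\ge e^{-\beta q-o(q)}$. Then (5.6) becomes

$$
|\psi_{z_l}|\le e^{-(L-\beta)q+o(q)}\max\bigl(|\psi_{z_{l-1}}|,|\psi_{z_{l+1}}|\bigr)\qquad(0<|l|\le n).
$$

*Step 3: iteration.* For $|l|\le n/2$, the last inequality can be applied $|l|$ times in succession. Hence

$$
|\psi_{z_l}|\le C(1+|l|q)\,e^{-(L-\beta-o(1))|l|q}.
$$

Choose $l$ with $z_l\le y\le z_{l+1}$. By (2.3) and (5.5),

$$
|\psi_y|\le e^{o(q)}\sum_{k\in\{l,l+1\}}e^{-L|y-z_k|}|\psi_{z_k}|.
$$

Here $q\le4|y|$, $|k|q\le5|y|+1$ and $|y-z_k|+|k|q\ge|y|-1$. This proves (5.2), and Schnol's theorem gives (a). ∎

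*Proof of Theorem 1.2(b).* We recall the sharp Gordon argument of [AYZ]. Suppose $L(E)<\beta'<\beta(\alpha)$, and let $q\to\infty$ with $\|q\alpha\|_{\mathbb T}\le e^{-\beta'q}$. Unique ergodicity gives $\|\mathcal T_k\|\le C_\epsilon e^{(L+\epsilon)k}$ uniformly in the phase [Fu]. Since $f$ is Lipschitz, telescoping shows that $\mathcal T_q(\omega\pm q\alpha)-M_q\to0$, where $M_q=\mathcal T_q(\omega)$. The same holds for the inverses, as the matrices lie in $\mathrm{SL}(2,\mathbb R)$.

If $\Psi$ is the initial vector of an $\ell^2$ solution, then $M_q\Psi$, $M_q^2\Psi$ and $M_q^{-1}\Psi$ all tend to zero. By the Cayley–Hamilton theorem,

$$
(\operatorname{tr}M_q)\Psi=M_q\Psi+M_q^{-1}\Psi,\qquad\Psi=(\operatorname{tr}M_q)M_q\Psi-M_q^2\Psi.
$$

These identities force $\Psi=0$, so $E$ is not an eigenvalue. Singularity on $\{L>0\}$ for every phase follows from [WZZ, Corollary 1.1]. It gives a carrier of zero capacity for every $\omega$ when the base is uniquely ergodic and the coefficients are continuous. ∎

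### 5.3. Continuous sampling functions

Now $\mathbb P$ has no atoms, so almost no point is periodic. Given $n$ and $\eta>0$, there are finitely many continuous functions $\chi_i:\Omega\to[0,1]$ such that:

- their supports are disjoint, and each has measure at most $\eta$;
- with probability at least $1-\eta$, the points $\omega,\dots,T^n\omega$ lie in distinct sets $\{\chi_i=1\}$.

To construct them, partition $\Omega$ into Borel sets of small diameter, approximate these from inside by compact sets, and apply Urysohn's lemma. Call $\sum_i\zeta_i\chi_i$ an *$(n,\eta)$-noise* if the $\zeta_i$ are independent and uniform on $[0,1]$. We write $\mathbf E$ for expectation over such variables.

**Lemma 5.1.** *There is a continuous Diophantine map $X:\Omega\to\mathbb T$.*

*Proof.* Let $X=\sum_{j\ge1}2^{-j}W_j\bmod1$, where the $W_j$ are independent $(2^j,4^{-j})$-noises. Put $p_{n,j}=\mathbb P\{\|x_n-x_0\|_{\mathbb T}\le8^{-j}\}$. For $1\le n\le2^j$, integrating first over the coefficient of $W_j$ at $T^n\omega$ gives $\mathbf Ep_{n,j}\le3\cdot4^{-j}$.

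Hence some realization has $\sum_j2^{j/2}\sum_{n\le2^j}p_{n,j}<\infty$. For this realization, $p_{n,j}\le Cn^{1/2}2^{-j/2}$ for all $n$ and $j$. This is (1.3) with $\tau=1/2$ and $\kappa=1/6$. ∎

The next lemma is classical, and the argument goes back to [F, KuS].

**Lemma 5.2.** *There is a continuous $c:\mathbb R\setminus\{0\}\to(0,\infty)$ such that for all $n\ge2$ and all real $b_1,\dots,b_n$,*

$$
\mathbf E\log\left\|\prod_{k=n}^1\begin{pmatrix}b_k+a\zeta_k&-1\\1&0\end{pmatrix}\right\|\ge c(a)\,n .
$$

*Proof.* The group $\mathrm{SL}(2,\mathbb R)$ acts unitarily on $L^2(\mathbb R)$ through Möbius maps, by $\mathcal U_Mg=|(M^{-1})'|^{1/2}\,g\circ M^{-1}$. For $g_0(x)=(\pi(1+x^2))^{-1/2}$, the number $\langle\mathcal U_Mg_0,g_0\rangle$ is the average of $\|M^{-1}v\|^{-1}$ over unit vectors $v$. It is therefore at least $\|M\|^{-1}$.

The expected unitary of one factor is a translation times $SR$. Here $S$ is convolution with the law of $a\zeta$, and $R$ is the unitary of $x\mapsto-1/x$. Since $S$ commutes with translations, the product $M$ in the statement satisfies

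$$
\mathbf E\|M\|^{-1}\le\|SRS\|^{\lfloor n/2\rfloor}.
$$

The norm on the right is continuous in $a$. By Jensen's inequality it suffices to prove $\|SRS\|<1$.

Suppose instead that $\|SRSu_k\|\to1$ for unit vectors $u_k$, and put $g_k=Su_k$. Then $\|g_k\|\to1$. The Fourier multiplier of $S$ has modulus bounded away from $1$ outside any neighbourhood of $0$. So the Fourier transforms of $u_k$, $g_k$ and $Rg_k$ concentrate at $0$. Consequently $g_k$ and $Rg_k$ tend to zero in $L^2(-1,1)$. This contradicts

$$
\|g_k\|^2=\|g_k\|_{L^2(-1,1)}^2+\|Rg_k\|_{L^2(-1,1)}^2. \qquad∎
$$

**Lemma 5.3.** *In the scalar case of (D), let $F$ satisfy Proposition 3.2. For every $E$, every $\lambda\ne0$ and all sufficiently large $n$,*

$$
L(E)\ge\frac1n\int\log\|\mathcal T_n\|\,d\mathbb P-n^{-1/2}.
$$

*Proof.* Let $\delta=\exp(-n^{1/3})$. The entries of $\mathcal T_n$ are $\pm\det(E-H_I)$, where $I$ is $[0,n-1]$ with at most two endpoints removed. Replacing $E$ by $E+i\delta$ increases their moduli. At $E+i\delta$, removing an endpoint multiplies the determinant by a resolvent entry, of modulus at most $1/\delta$. Thus

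$$
\|\mathcal T_n\|\le2\delta^{-2}|\det(E+i\delta-H_{[0,n-1]})|.
$$

By (2.5) and integration by parts,

$$
\frac1n\int\log\|\mathcal T_n\|\,d\mathbb P\le\int\log|E+i\delta-x|\,d\mathcal N(x)+O(n^{-2/3}).
$$

By (2.4), the last integral exceeds $L(E)$ by at most

$$
\delta+\int_{|E-x|<\sqrt\delta}\log\frac1{|E-x|}\,d\mathcal N(x).
$$

This is $O(n^{-1})$ by (5.1). ∎

*Proof of Theorem 1.3.* Fix $X$ from Lemma 5.1. Put $\gamma_j=\min\{c(a):2^{-j}/j\le|a|\le j\}$, and choose integers $n_j\ge2$ tending to infinity with $n_j^{-1/2}<\gamma_j/2$. Let $W_j$ be $(n_j,\eta_j)$-noises, independent of each other and of $F$, with $\eta_j$ chosen below. For an arbitrary $f_0\in C(\Omega)$, consider

$$
f=f_0+\sum_{j\ge1}2^{-j}W_j+F\circ X .
$$

Conditioning on the $W_j$ shows that the conclusions of Theorem 1.4, Corollary 1.5 and Lemma 5.3 hold almost surely. It remains to prove positivity of $L$.

Fix $F$ and $j\ge\|f_0+F\circ X\|_\infty+1$, and condition on all $W_i$ with $i\ne j$. On the set $Q_j=\{|E|\le j,\ 1/j\le|\lambda|\le j\}$, consider

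$$
\Theta_j(E,\lambda)=\frac1{n_j}\int\log\|\mathcal T_{n_j}\|\,d\mathbb P .
$$

The integrand is nonnegative. It is bounded and Lipschitz in $(E,\lambda)$, with constants depending only on $j$ and $n_j$. Lemma 5.2 with $a=-2^{-j}\lambda$ gives $\mathbf E\Theta_j\ge(1-\eta_j)\gamma_j$.

The integrands at $\omega$ and $\omega'$ are independent unless the support of some $\chi_i$ meets both orbit segments. Such pairs have $\mathbb P^2$-measure at most $n_j^2\eta_j$. Hence $\Theta_j$ has variance at most $C_j\eta_j$.

Apply Chebyshev's inequality on a finite net in $Q_j$. We can choose $\eta_j$, independently of $f_0$ and $F$, so that $\Theta_j\ge\gamma_j/2$ on all of $Q_j$ with probability at least $1-2^{-j}$. Almost surely this holds for all large $j$.

Given $E$ and $\lambda\ne0$, Lemma 5.3 now yields, for large $j$,

$$
L(E)\ge\gamma_j/2-n_j^{-1/2}>0.
$$

Since $L$ is continuous and tends to infinity with $|E|$, we have $\inf_EL(E)>0$. Theorem 1.4 gives localization on $\mathbb R$. ∎
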